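# The conformal shape of a recursive triangulation of the disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite plane tree has a canonical drawing in the complex plane, its true form. We prove that the true forms of the trees dual to the recursive laminations of Curien and Le Gall converge almost surely to a dendrite. Its Riemann map identifies exactly the endpoints of the chords of the limit triangulation. More generally, every random recursive lamination satisfying mild moment and irreducibility conditions has a unique conformal welding, which is Hölder continuous. The Brownian triangulation, treated by Lin and Rohde, is one member of this class. The proofs rest on a deterministic welding criterion, under which convergence of laminations at a logarithmic rate implies convergence of true forms.

## 1. Introduction and main results

Curien and Le Gall [8] build a random triangulation of the disk greedily. Pairs of independent uniform points of the circle are offered one at a time, and the chord joining a pair is accepted unless it crosses a chord accepted earlier. Let $\mathfrak L_n$ be the set of chords accepted among the first $n$ offers, and $N_n$ their number. The closure $\mathfrak L_\infty$ of the set of all accepted chords is a triangulation: no chord can be added to it. The regions cut out by $\mathfrak L_n$ are the vertices of a dual tree $T_n$. Broutin and Sulzbach [7] proved that $T_n$, suitably rescaled, converges almost surely to a real tree $\mathcal T_{\mathscr M}$.

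That limit is an abstract metric space, whereas $T_n$ is a plane tree and therefore has a canonical drawing. We show that these drawings converge, and that the limit is obtained by conformally gluing the circle to itself along $\mathfrak L_\infty$. The argument uses no exact formula for the limit triangulation, and it applies to a large class of recursive models.

### 1.1. Laminations, true forms and recursive models

*Setting and notation.* We identify $\mathscr C=\mathbb R/\mathbb Z$ with the unit circle and write $[\![x,y]\!]$ for the chord from $x$ to $y$. Two distinct chords *cross* if they meet in the open disk. A *lamination* is a set of chords without crossings. The distance between two chords is the larger of the distances between corresponding endpoints.

Let $\Sigma$ be the set of continuous maps $g:\{|z|\ge1\}\to\mathbb C$ that are holomorphic and injective on $\{|z|>1\}$, with $g(z)=z+O(1/z)$ at infinity. We abbreviate $g(e^{2\pi ix})$ to $g(x)$. The map $g$ *welds* a lamination if $g(x)=g(y)$ for each of its chords $[\![x,y]\!]$.

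A *dendrite* is a locally connected continuum containing no Jordan curve. A compact set is *removable* if every homeomorphism of the sphere that is conformal off the set is a Möbius map. The letters $c,C$ denote positive constants that may change from line to line.

*Foldings and true forms.* A *folding* is a partition of $\mathscr C$ into finitely many arcs, matched in pairs without crossings. Matched arcs are glued by the decreasing affine map, and the chords of the folding join glued points.

The contour of a plane tree with $N$ edges defines a folding with $2N$ equal arcs. For $T_n$, the $j$th chord endpoint after $0$ receives the arc $[(j-1)/2N_n,\,j/2N_n]$. It is classical that exactly one $g\in\Sigma$ welds such a folding. The tree $g(\mathscr C)$ is the *true form*. It equals $P^{-1}([-1,1])$ for a Shabat polynomial $P$, that is, one with critical values in $\{-1,1\}$; see [6, 12].

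*Recursive laminations.* Fix $d\ge2$. A *pattern* consists of:

- finitely many disjoint inscribed polygons cutting the disk into $d$ pieces, where a chord counts as a polygon with two vertices;
- a base point of $\mathscr C$ in each piece;
- weights $W_1,\dots,W_d>0$ with sum one.

We identify a piece with its closed trace on $\mathscr C$, and write $\xi_1,\dots,\xi_d$ for the lengths of the pieces. Gluing the arcs of a piece end to end gives a circle. We identify this circle with $\mathscr C$ by rescaling it and using the base point.

Take independent copies of a random pattern, indexed by the finite words $v$ on $\{1,\dots,d\}$. Start from the *fragment* $F_\varnothing=\mathscr C$, of *mass* $m_\varnothing=1$. Drawing the pattern of index $v$ in the circle of $F_v$ cuts it into fragments $F_{vi}$, of masses $m_{vi}=m_vW_i^{(v)}$. The recursive lamination $\mathfrak L$ is the closure of the set of sides of all the polygons. A *pocket* is an open arc between two consecutive vertices of one polygon.

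Let $\xi_*$ be the least distance between two vertices of the pattern, and let $W_*=\min_iW_i$. We assume:

**(R1)** For some $\alpha>0$, $\mathbf E[\xi_*^{-\alpha}+W_*^{-\alpha}]<\infty$ and $\sup_x\mathbf E[\operatorname{dist}(x,\text{vertices of the pattern})^{-\alpha}]<\infty$.

**(R2)** For all $x\in\mathscr C$ and $\delta>0$, with positive probability $x$ lies in a pocket, of any generation, of length less than $\delta$.

Spread $m_v$ uniformly on $F_v$ for $|v|=n$, and let $\lambda$ be a weak limit point as $n\to\infty$. We check in Section 3 that $\lambda(F_v)=m_v$ and that $\Phi(x)=\lambda[0,x]$ is a homeomorphism. Our statements hold for every choice of the limit point. If $W_i=\xi_i$, then $\Phi$ is the identity.

### 1.2. Main results and general approach

**Theorem 1.1.** *Almost surely, exactly one $f\in\Sigma$ welds $\mathfrak L_\infty$. It is Hölder continuous on $\mathscr C$, the set $K=f(\mathscr C)$ is a dendrite, and for $x\ne y$,*
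$$f(x)=f(y)\iff[\![x,y]\!]\in\mathfrak L_\infty .$$
*Almost surely, the maps $g_n\in\Sigma$ defining the true forms of $T_n$ converge uniformly to $f$. In particular, the true forms converge to $K$ in Hausdorff distance.*

Existence and uniqueness are special cases of the following result.

**Theorem 1.2.** *Assume (R1) and (R2). Almost surely, exactly one $f\in\Sigma$ welds $\Phi(\mathfrak L)$. It is Hölder continuous on $\mathscr C$, and $f(\mathscr C)$ is a removable dendrite. Moreover, $f(x)=f(y)$ if and only if $[\![x,y]\!]$ crosses no chord of $\Phi(\mathfrak L)$.*

*Remark.* If the law of the polygons is rotation invariant, then the second half of (R1) holds for $\alpha<1$, and (R2) is automatic. Indeed, some piece is a single arc of length at most $1/2$, and $x$ lies in its middle third with positive probability. If this happens again in the circle of that piece, the new arc avoids the gluing point. Repeating gives pockets around $x$ of length at most $2^{-n}$.

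Thus Theorem 1.2 covers $\mathfrak L_\infty$, and the laminations by uniform polygons of Curien and Peres [9]. By Aldous' decomposition [1], it also covers the Brownian triangulation. There the pattern is a uniformly rotated triangle with $\mathrm{Dirichlet}(\frac12,\frac12,\frac12)$ arcs. In each case the weights may have any law with a finite negative moment.

*A deterministic criterion.* A *frame* of scale $\ell\le1$ is a nonempty union $F\ne\mathscr C$ of finitely many disjoint closed arcs of length at most $\ell$, possibly points. Each complementary arc $(p,q)$ is equipped with a probability measure on pairs $(x,y)$ such that
$$p<x<y<q,\qquad x-p\le\ell,\qquad q-y\le\ell .$$
The *modulus* $\omega(t)$ is the largest mass that a marginal of one of these measures gives to an arc of length $t$. For $M\ge1$ and $\gamma\in(0,1]$, the frame is an *$(M,\gamma)$-gate* for a lamination $L$ if:

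- it has at most $M$ arcs;
- its measures are carried by chords of $L$;
- $\omega(t)\le M(t/\ell)^\gamma$ for all $t$.

**Theorem 1.3.** *Let $L$ be a lamination. Suppose that, for some $M$ and $\gamma$, every point of $\mathscr C$ belongs to $(M,\gamma)$-gates of arbitrarily small scale. Fix such a family of gates.*

(i) *Exactly one $f\in\Sigma$ welds $L$. The complement of $f(\{|z|>1\})$ is $f(\mathscr C)$, and it is a removable dendrite of zero area. One has $f(x)=f(y)$ if and only if finitely many chords of $L$ cross $[\![x,y]\!]$.*

(ii) *Let $g_n\in\Sigma$ weld a folding whose arcs have length at least $\delta_n$, where $\delta_n\to0$. Suppose that for each gate measure there are numbers $\eta_n$, with $\eta_n^\gamma\log(1/\delta_n)\to0$, such that almost every chord is within $\eta_n$ of a chord of the $n$th folding. Then $g_n\to f$ uniformly.*

For true forms with $N$ edges, it therefore suffices to approximate $L$ within $o((\log N)^{-1/\gamma})$. No estimate on the small-scale structure of the discrete trees is required.

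*The homogeneous lamination.* In the second model of [7, 8], each step picks a fragment uniformly at random and joins two uniform points of it. Let $T_n^h$ be the dual tree. The proportions of chords falling in the two children of a fragment converge to weights $(W_1,W_2)$. By Pólya's urn, $W_1$ is uniform, and these weights are independent of each other and of the chords. Let $\Phi$ be the corresponding homeomorphism.

**Theorem 1.4.** *Almost surely, the maps defining the true forms of $T_n^h$ converge uniformly to the welding of $\Phi(\mathfrak L)$.*

*About the main ideas.* A gate produces a family of closed curves surrounding the image of a point. The family is rich enough that each gate reduces the oscillation of a welding by a fixed factor.

The probabilistic difficulty is to find gates around *every* point. Exceptional points lie in fragments that have many arcs, or that are badly matched with their neighbours. We build the gate of a fragment entirely from the subtrees of its siblings and its ancestors' siblings, which are independent of its own descendants. One function then measures all the defects of the gate. This function contracts in expectation even after summing over the children, so a first moment bound treats all points at once.

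### 1.3. Related work on conformal laminations

Biane [5] and Barnes [4] studied true forms of uniform random trees. The closest earlier work is that of Lin and Rohde [15]. They characterized the laminations of dendrites whose complement is a John domain, welded the Brownian lamination, and proved that uniform true trees converge in distribution to this welding. We are not aware of a published counterpart for another continuum random tree.

Gates are a variant of the chains of glued intervals in [15] and of the gluing circuits that Huang [11] uses for quadratic laminations. Controlling a random welding through annuli at many scales is also the method of Astala, Jones, Kupiainen and Saksman [2]. Theorem 1.3 asks only for a sequence of good scales at each point, however sparse. For uniqueness under this weak condition we use a theorem of Ntalampekos [16], which extends that of Heinonen and Koskela [10].

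In general, true forms can approximate any continuum [6]. Even the truncated trivalent tree has a limit that is not a dendrite [12].

*Plan of the paper.* Section 2 proves Theorem 1.3, and Section 3 proves Theorem 1.2. Section 4 treats the two discrete models. Section 5 relates $K$ to $\mathcal T_{\mathscr M}$ and gives a linear formula for $f$.

## 2. A deterministic construction of the welding

We use coordinates $(u,t)\in\mathscr C\times[0,\infty)$, with $z=e^{2\pi(t+iu)}$, and write $|Dg|$ for the dilation factor of $g$ in these coordinates.

Say that $g\in\Sigma$ *closes* a frame if $g(x)=g(y)$ almost surely under each of its measures. Given such a frame with $k$ arcs, sample a pair in each complementary arc and a uniform $\theta\in[2,3]$, all independently. Removing the sampled open arcs $(x,y)$ leaves $k$ disjoint closed arcs, the *bases*. They have length at most $3\ell$, and their interiors cover $F$.

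Over a base $[y,x']$, erect the *tent* formed by the segments $(y+\theta t,t)$ and $(x'-\theta t,t)$, up to their meeting point. The tents are disjoint and have height at most $\ell$. Their images under $g$ join into a closed curve $\Gamma$. Let $O$ be the open set of points around which $\Gamma$ winds an odd number of times. It lies in the convex hull of $\Gamma$.

**Lemma 2.1.**

(a) *If $\zeta$ has positive height and lies on no tent, then $g(\zeta)\in O$ if and only if $\zeta$ is under a tent.*

(b) *There is a function $\psi\ge0$ with $\int\psi(u,t)^2du\le Ck^2\,t^{-1}\omega(t)\mathbf 1_{\{t\le\ell\}}$ such that, for all Borel $\rho\ge0$ on $\mathbb C$,*
$$\mathbf E\int_\Gamma\rho\,|dw|\le\iint\psi\,(\rho\circ g)\,|Dg|\,du\,dt\le\|\psi\|_2\|\rho\|_2 .$$

(c) *If $\int_0^1\omega(t)\,dt/t<\infty$, then $\Gamma$ almost surely avoids any given point.*

We first draw the consequences, and prove the lemma at the end of the section. By (a) and continuity, $g$ maps the bases into the convex hull of $\Gamma$.

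**Lemma 2.2.** *Let $g$ close $N$ frames, each with at most $M$ arcs, whose scales satisfy $\ell_{j+1}\le\ell_j/2$. Suppose that*
$$\omega_j(t)\le M(t/\ell_j)^\gamma+e(t),\qquad\int_0^1e(t)\,\frac{dt}t\le\frac1N .$$
*If $x$ and $y$ almost surely lie in the bases of every frame, then $|g(x)-g(y)|\le Ce^{-cN}$. The constants depend only on $M$ and $\gamma$.*

*Proof.* Assume that $D=|g(x)-g(y)|>0$. The normalization of $\Sigma$ implies that $g(\{t\le1\})$ has diameter at most an absolute constant $R$. Let
$$\rho(w)=\frac{\mathbf 1_{\{|w-g(x)|\le R\}}}{|w-g(x)|+D},\qquad\text{so that}\quad\|\rho\|_2^2\le2\pi\log(1+R/D).$$
Let $\Gamma_j$ be the curve of the $j$th frame, and $r$ its largest distance from $g(x)$. Its convex hull contains $g(x)$ and $g(y)$, so $\operatorname{diam}\Gamma_j\ge r\ge D$. Hence $\int_{\Gamma_j}\rho\,|dw|\ge1/2$.

On the other hand, Minkowski's inequality at each height gives
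$$\Big\|\sum_j\psi_j\Big\|_2^2\le C\int_0^1\Big(\sum_j\omega_j(t)^{1/2}\mathbf 1_{\{t\le\ell_j\}}\Big)^2\frac{dt}t\le C\sum_{i,j}2^{-\gamma|i-j|/2}+CN^2\int_0^1e(t)\frac{dt}t\le CN .$$
Sum the first inequality of Lemma 2.1(b) over $j$ and apply Cauchy–Schwarz. This yields $N^2/4\le CN\log(1+R/D)$. ∎

We shall also *trim* gates. Choose $\kappa\in(0,1/4)$ with $2M(2\kappa)^\gamma\le1/4$. Condition each measure on $x-p\ge2\kappa\ell$, on $q-y\ge2\kappa\ell$, and on $y-x$ exceeding a small positive number. This discards at most half of the mass. If $\ell\le1/2$, the closed $\kappa\ell$-neighbourhood of $F$, with the trimmed measures, is a $(4M,\gamma)$-gate of scale $2\ell$.

**Proof of Theorem 1.3.** Call $g\in\Sigma$ *admissible* if it closes all the gates of the fixed family.

*Step 1: compactness.* Let $(g_n)$ be as in (ii), and consider one trimmed measure. Move each sampled chord to a chord of the $n$th folding at distance at most $\eta_n$. Then slide it uniformly within a fraction $\delta_n$ of its pair of matched arcs. The sliding moves each endpoint by at most $\delta_n$ and gives it a density at most $\delta_n^{-2}$.

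For large $n$, the new measures make the $\kappa\ell$-neighbourhood of $F$ a frame of scale $2\ell$ that $g_n$ closes. Its modulus is at most $2M(t/\ell)^\gamma+e_n(t)$, where
$$e_n(t)=\min\{A_n,\,t\delta_n^{-2}\},\qquad A_n=2M\big(2(\eta_n+\delta_n)/\ell\big)^\gamma .$$
Consequently $\int_0^1e_n(t)\,dt/t=O(A_n\log(1/\delta_n))\to0$.

Fix $N$. Each point belongs to $N$ gates whose scales decrease at least by halves, and the enlarged gates contain a neighbourhood of that point. Finitely many such neighbourhoods cover $\mathscr C$. By Lemma 2.2, for large $n$ the oscillation of $g_n$ on each of them is at most $Ce^{-cN}$. Thus the bounded sequence $(g_n)$ is equicontinuous on $\mathscr C$.

By the maximum principle and Hurwitz's theorem, every subsequence has a further subsequence converging uniformly to a member of $\Sigma$. The limit is admissible because $\eta_n\to0$.

*Step 2: existence.* Choose a $1/n$-net of $L$ with at most $n^2$ chords. Move their endpoints by $O(1/n)$, without creating crossings, so that they are at mutual distances at least $cn^{-3}$. Cut the circle at these endpoints and at the midpoints between consecutive ones. On each side of each chord, match the two half-arcs adjacent to it. This is a folding as in (ii).

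It is welded by a member of $\Sigma$. To see this, let $\phi$ be the piecewise affine map sending its arcs to equal arcs, and let $g$ be the map of the resulting true form. Then $(u,t)\mapsto g(\phi(u),t)$ is quasiconformal. By the measurable Riemann mapping theorem, it becomes conformal and normalized after composition with a homeomorphism of the plane. Step 1 now provides an admissible map.

*Step 3: the fibres.* Let $g$ be admissible and $x\ne y$. There are two cases.

Suppose first that a measure of some gate containing $x$ charges the chords crossing $[\![x,y]\!]$. There are then infinitely many such chords, since the marginals have no atoms. With positive probability $y$ is outside all the bases, while $x$ is interior to one. By Lemma 2.1(a) and (c), some curve $\Gamma$ avoids $g(x)$ and $g(y)$ and has different winding numbers around them. So $g(x)\ne g(y)$.

Otherwise, $y$ lies almost surely in the bases of every gate containing $x$. Lemma 2.2 then gives $g(x)=g(y)$.

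Hence all admissible maps have the same fibres, and they weld $L$. The fibre of $x$ is covered by $M$ arcs of length $3\ell$ for arbitrarily small $\ell$, so it has at most $M$ points.

Suppose that $g(x)=g(y)$ and that $[\![x',y']\!]\in L$ crosses $[\![x,y]\!]$. The corresponding geodesics of the exterior disk are mapped to two Jordan curves, which cross transversally at one point. They must meet again, and this forces $g(x')=g(x)$. So only finitely many chords of $L$ cross $[\![x,y]\!]$.

Let $K$ be the complement of $g(\{|z|>1\})$, so that $\partial K=g(\mathscr C)$. Suppose that the interior of $K$ has a component $U$. Pick distinct points $g(x),g(y)\in\partial U$. The curve from the first case separates them, yet it avoids the connected set $U\cup\{g(x),g(y)\}$, which is impossible. Thus $K=g(\mathscr C)$ is a locally connected continuum with empty interior and connected complement. It is therefore a dendrite.

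*Step 4: uniqueness.* Let $f$ and $g$ be admissible, and let $K=f(\mathscr C)$. By Step 3, $h=g\circ f^{-1}$ is a homeomorphism of the plane, conformal off $K$.

Say that an open set has eccentricity at most $H$ if it contains a disk and lies in the concentric disk $H$ times as large. Theorem 1.2 of [16] states that $h$ is quasiconformal if the following holds for some $H$: every point lies in arbitrarily small open sets $O$ such that $O$ and $h(O)$ have eccentricity at most $H$. This is clear off $K$, so consider a point $f(x)$.

Take a gate of small scale $\ell$ containing $x$, with trimmed measures. Choose a point $u_i$ in each of its arcs, and put
$$\zeta_i=(u_i,\kappa\ell/4),\qquad r_i=\ell\,|Df(\zeta_i)| .$$
The disk of radius $\kappa\ell/8$ about $\zeta_i$ is always under the $i$th tent. By Koebe's theorem its image contains $B_i=B(f(\zeta_i),cr_i)$, so $B_i\subset O\setminus K$. The apex of the tent is at bounded hyperbolic distance from $\zeta_i$, so its image is within $C_0r_i$ of $f(\zeta_i)$.

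Apply Lemma 2.1(b) to $\rho(w)=1/|w-f(\zeta_i)|$, restricted to the annulus of radii $C_0r_i$ and $AC_0r_i$. By Markov's inequality, the image of the $i$th tent reaches the outer circle with probability at most $C(\log A)^{-1/2}$.

For a large constant $A$, we can therefore choose the tents so that this happens for no $i$, either for $f$ or in the analogous sense for $g$, and so that $f(x)\notin\Gamma$. Then $f(x)\in O$ and $\operatorname{diam}O\le C\max_ir_i$. Thus $O$ has bounded eccentricity. The same holds for $h(O)$, which is the set built from $g$ with the same tents.

By Koebe's theorem and the continuity of $f$, $\max_ir_i\to0$ as $\ell\to0$. So $h$ is quasiconformal. The disks $B_i$ also show that $K$ has no Lebesgue density point, so it has zero area. Hence $h$ is conformal, and the normalization gives $f=g$.

Finally, let $h$ be any homeomorphism of the sphere that is conformal off $K$. After composition with a Möbius map, $h\circ f$ is admissible and therefore equals $f$. So $K$ is removable. This proves (i), and (ii) follows from Step 1. ∎

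**Proof of Lemma 2.1.** The map $g$ is injective on $\{t>0\}$, and the image of this set is disjoint from $g(\mathscr C)$. So the image of the vertical ray from $\zeta$ crosses $\Gamma$ exactly once if $\zeta$ is under a tent, and misses $\Gamma$ otherwise. This proves (a).

At height $t$, the position $y+\theta t$ has density $t^{-1}\mathbf P(u-3t\le y\le u-2t)\le\omega(t)/t$. The square of this density therefore has integral at most $\omega(t)/t$. The same is true of $x'-\theta t$. Let $\psi$ be four times the sum of the $2k$ densities for $t\le\ell$, and zero above. Since $\sqrt{1+\theta^2}\le4$, Fubini's theorem gives the first inequality in (b). Cauchy–Schwarz and a change of variables give the second.

For (c), take $\rho(w)=1/(|w-w_0|\log(1/|w-w_0|))$ near the given point $w_0$. This function is square integrable, and every nonconstant curve through $w_0$ has infinite $\rho$-length. ∎

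## 3. Gates in recursive laminations

Assume (R1) and (R2), and put $b=\alpha/2$. Apply the Borel–Cantelli lemma to the sums of the squares, and of the $(-\alpha)$th powers, of the masses and lengths in generation $n$. Almost surely, for large $n$,
$$e^{-Cn}\le m_v,\ |F_v|\le e^{-cn}\qquad\text{for all }|v|=n.\tag{3.1}$$
Each point has a neighbourhood meeting at most two fragments of generation $n$. Hence $\lambda$ has no atoms, and $\lambda(F_v)=m_v$. Lemma 3.3 below shows that every arc contains a fragment, so $\Phi$ is a homeomorphism.

The *ports* of $F_v$ are the gluing points of its circle. Let $k_v$ be their number. By (R1), almost surely no new vertex falls on a port.

Each port is a side of a polygon. Let $\widehat F_v$ be $F_v$ together with all the vertices of these polygons. The complementary arcs of $\widehat F_v$ are pockets, which we call the *outer pockets* of $v$. There are at most $dk_v$ of them.

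**Proposition 3.1.** *There are constants $M,\gamma,c,C$ such that, almost surely, the following holds for all large $n$ and all $|v|=n$. The word $v$ has at least $cn$ ancestors $u$, with masses decreasing at least by halves, for which $\Phi(\widehat F_u)$ is an $(M,\gamma)$-gate of scale $m_u$ for $\Phi(\mathfrak L)$. Furthermore, every arc of $F_v$ has length at least $e^{-Cn}$.*

The measures come from the next lemma. For a pocket $e=(p,q)$, let $H_e$ be the fragment, created together with $e$, that lies in $[p,q]$ and has $\{p,q\}$ as a port.

**Lemma 3.2.** *There are constants $a\in(0,b]$, $\gamma\in(0,1]$ and $C$ with the following property. Condition on the patterns of the strict ancestors of $H=H_e$. Suppose that, in the circle of $H$, the port $\{p,q\}$ is at distance at least $\delta\in(0,1/2]$ from the other ports.*

*The patterns of $H$ and its descendants then determine a filtration $(\mathcal G_j)$ and adapted numbers $m(H)\ge t_1>t_2>\cdots\to0$ and $s_j\in(0,t_j]$, such that:*

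(a) *For each $j$ there is a probability measure $\mu_j$ on chords $[\![x,y]\!]$ of $\mathfrak L$ with $p<x<y<q$ and $\lambda[p,x],\lambda[y,q]\le t_j$. Its marginals give mass at most $(\lambda(I)/s_j)^\gamma$ to each arc $I$.*

(b) *For $m>0$, let $J(m)=\min\{j:t_j\le m\}$ and $X_e(m)=(m/s_{J(m)})^a$. Then*
$$\mathbf E[X_e(m)]\le C\delta^{-b}\big(1+(m/m(H))^a\big),\qquad\mathbf E[X_e(m)\mid\mathcal G_j]\le C\ \text{ on }\{t_j>m\}.$$

(c) *Almost surely, for each $j$ and all large $r$, every chord in the support of $\mu_j$ is within $\lambda$-distance $e^{-cr}$ of a side drawn before generation $r$.*

We postpone the proof and first deduce the proposition and the theorem.

**Proof of Proposition 3.1.** Put $V(\varnothing)=1$, and otherwise
$$V(v)=\sum_{I\text{ arc of }F_v}\Big(\frac{|F_v|}{|I|}\Big)^b+\sum_{e\text{ outer pocket of }v}X_e(m_v).$$
By convexity, $V(v)\ge\max(1,k_v^{1+b})$.

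Let $\mathcal F_v$ contain the patterns of the strict ancestors of $v$. For each $u\preceq v$ and each outer pocket $e$ of $u$, let it also contain the information in $H_e$ up to the stopping time $J(m_u)$. Then $V(u)$ is $\mathcal F_v$-measurable for all $u\preceq v$.

The fragments $H_e$ that occur are distinct siblings of $v$ or of its ancestors. Their subtrees are therefore independent of each other and of the patterns along the line to $v$, including the pattern of $v$.

Now draw that pattern. In the circle of $F_v$, let $\delta$ be the least distance from a new vertex to a port or to another new vertex. By (R1), $\mathbf E[\delta^{-\alpha}\mid\mathcal F_v]\le C(1+k_v)$. The terms of $\sum_iV(vi)$ are of four kinds.

1. An arc that is not cut passes to one child. Its term is multiplied by at most $\max_i\xi_i^b$.
2. At most $4d$ arcs have a new endpoint. Each contributes at most $\delta^{-b}$.
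3. An outer pocket of $v$ passes to exactly one child $vi$. If $t_{J(m_v)}\le m_{vi}$, its term is multiplied by $W_i^a$. Otherwise its new term has conditional expectation at most $C$, by Lemma 3.2(b).
4. A bounded number of outer pockets are new. Given the pattern, each has expected contribution at most $C\delta^{-b}W_*^{-a}$, again by Lemma 3.2(b).

Using Cauchy–Schwarz for the last kind, we obtain
$$\sum_{i=1}^d\mathbf E[V(vi)\mid\mathcal F_v]\le\theta_0V(v)+C(1+k_v),$$
where $\theta_0=\max\{\mathbf E\max_i\xi_i^b,\ \mathbf E\max_iW_i^a\}<1$.

Since $k_v\le V(v)^{1/(1+b)}$, the second term is negligible when $V(v)$ is large. Hence there are $M_0$, $\theta<1$ and $C_1>1$ such that
$$\sum_{i=1}^d\mathbf E[V(vi)\mid\mathcal F_v]\le\chi(v)V(v),\qquad\chi(v)=\begin{cases}C_1&\text{if }V(v)\le M_0,\\ \theta&\text{otherwise.}\end{cases}\tag{3.2}$$
Call $v$ *good* in the first case. By induction,
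$$\mathbf E\sum_{|v|=n}V(v)\prod_{u\prec v}\chi(u)^{-1}\le1 .$$
So the probability that some word of length $n$ has at most $c_0n$ good ancestors is at most $(\theta^{1-c_0}C_1^{c_0})^n$. This is summable for small $c_0$.

Let $u\ne\varnothing$ be good. Then $k_u\le M_0$, and $s_{J(m_u)}\ge M_0^{-1/a}m_u$ for every outer pocket. By Lemma 3.2(a), the measures $\mu_{J(m_u)}$ make $\Phi(\widehat F_u)$ a gate of scale $m_u$, with $M$ depending only on the constants.

One of these pockets has a sibling of $u$ as its fragment $H_e$, and $m(H_e)\ge s_{J(m_u)}$. So the parent of $u$ has mass at least $(1+M_0^{-1/a})m_u$. We can therefore keep a fixed proportion of the good ancestors so that their masses decrease by halves.

Finally, (3.2) gives $\mathbf E\sum_{|v|=n}V(v)\le C_1^n$. Together with (3.1), this yields the lower bound on arcs. ∎

**Proof of Theorem 1.2.** By Proposition 3.1, Theorem 1.3 applies. A chord that crosses $\mathfrak L$ crosses a side. By Lemma 3.2(a), that side is a limit of other chords of $\mathfrak L$, so the chord crosses infinitely many of them. This identifies the fibres.

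Let $x\in\Phi(F_v)$, with $|v|=n$ large. After trimming and enlarging, the $cn$ gates of Proposition 3.1 all contain the $\kappa e^{-Cn}$-neighbourhood of $x$, by (3.1). Lemma 2.2 bounds the oscillation of $f$ there by $Ce^{-cn}$. Thus $f$ is Hölder continuous. ∎

It remains to prove Lemma 3.2, for which we use a finite configuration of pockets. Given an integer $L$ and $\varepsilon>0$, a *ladder* around $x$ consists of four pockets $(p_i,q_i)$, drawn before generation $L$, with
$$p_1<p_2<p_3<p_4<x<q_4<q_3<q_2<q_1 .$$
We also require that:

- each of $[p_2,p_3]$ and $[q_3,q_2]$ contains a fragment of generation $L$;
- all fragments of generation $L$ have mass at least $\varepsilon$;
- the point $x$ and the vertices drawn before generation $L$ are at mutual distances at least $\varepsilon$.

The *rails* of the ladder are $[p_1,p_4]$ and $[q_4,q_1]$. We single out three fragments of generation $L$. The fragment $G$ contains $x$. The fragments $R'$ and $R''$ lie inside the first and third pockets, and have the ports $\{p_1,q_1\}$ and $\{p_3,q_3\}$ respectively. Each of $R',R''$ has another port, its *exit*, whose complementary arc contains $x$.

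The same definition applies in the circle of any fragment, with generations, lengths and masses taken relative to that fragment. The point $x$ may then be a port. The *mass of the ladder* is the mass of that fragment.

**Lemma 3.3.** *There are constants $L,\varepsilon,C$ and $a\in(0,b]$ such that the following holds for all $x$ and all $\delta\in(0,1/2]$. There is an almost surely finite generation $\tau$, with $\tau+L$ a stopping time, at which the fragment containing $x$ has a ladder around $x$. The arc $[p_1,q_1]$ lies in that fragment and in $(x-\delta,x+\delta)$. The mass $t$ of the ladder satisfies $\mathbf E[t^{-a}]\le C\delta^{-b}$.*

*Proof.* Consider the fragment of generation $n$ containing $x$. Take the largest $r\le\delta$ such that it contains $(x-r,x+r)$, and let $D_n$ be $r$ divided by the length of the fragment. Let $\Delta$ be the distance, in its circle, from $x$ to the vertices of its pattern. Then
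$$D_{n+1}^{-b}\le(\max_i\xi_i)^bD_n^{-b}+\Delta^{-b}.$$
By (R1), there are $\theta_1<1$ and $C_2$, independent of $L\ge1$, such that
$$\mathbf E[D_{n+L}^{-b}\mid\text{past}]\le\theta_1D_n^{-b}+C_2 .\tag{3.3}$$
Fix $\delta_0\in(0,1/2)$ with $C_2\le(1-\theta_1)\delta_0^{-b}/2$.

We next choose $L$ and $\varepsilon$. Apply (R2) six times, each time in a fragment whose pattern is still unexplored. With positive probability we obtain four strictly nested pockets around $x$, within distance $\delta_0$ of it, and a further pocket in each of $(p_2,p_3)$ and $(q_3,q_2)$.

This configuration also serves for points near $x$, and it persists in later generations. By compactness there are $L$ and $\pi_0>0$ such that, for every $x$, it appears before generation $L$ with probability at least $2\pi_0$. The expected counting measure of the vertices drawn so far is finite and has no atoms. Hence, for small $\varepsilon$, the configuration is a ladder with probability at least $\pi_0$, uniformly in $x$.

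At each generation $jL$ with $D_{jL}\ge\delta_0$, look for such a ladder in the current fragment. Let $\tau$ be the first generation at which this succeeds. Put $U_j=D_{jL}^{-b}+2C_2/\pi_0$. Apply (3.3), using the choice of $\delta_0$ if $D_{jL}<\delta_0$ and the probability of success otherwise. In both cases,
$$\mathbf E[U_{j+1}\mathbf 1_{\{\text{no success at }jL\}}\mid\text{past}]\le(1-c)U_j .$$
Thus $\mathbf P(\tau\ge jL)\le C\delta^{-b}(1-c)^j$. By Cauchy–Schwarz,
$$\mathbf E[t^{-a}]\le\sum_{j\ge0}\mathbf P(\tau=jL)^{1/2}\,\mathbf E[W_*^{-2a}]^{jL/2},$$
which is at most $C\delta^{-b}$ for small $a$. ∎

**Proof of Lemma 3.2.** We first attach a measure to a ladder of mass $t$. Apply Lemma 3.3 in $R'$ and in $R''$, around their exits, with $\delta=\varepsilon$. This gives two new ladders. The rails of the first lie in $[p_1,p_2]$ and $[q_2,q_1]$, and those of the second lie in $[p_3,p_4]$ and $[q_4,q_3]$. Each new mass $t'$ satisfies $t'\le(1-\varepsilon)t$ and, conditionally, $\mathbf E[(t/t')^a]\le C$.

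Iterating gives $2^n$ ladders of level $n$. Let $t_*(n)$ be the least mass among levels $0,\dots,n$. Then $\mathbf E[(t/t_*(n))^a]\le C^n$. For a large constant $B\ge2$, the variable
$$Z=\sup_{n\ge0}B^{-n}\,t/t_*(n)$$
therefore has a bounded $a$th moment.

Let $\mu$ be a weak limit point of the uniform measures on the sides $[\![p_1,q_1]\!]$ of the ladders of level $n$. Each marginal gives mass $2^{-n}$ to each rail of level $n$ on its side. Consecutive rails are separated by a fragment of mass at least $\varepsilon t_*(n)$. So an arc $I$ with $\lambda(I)<\varepsilon tB^{-n}/Z$ has marginal mass at most $2^{1-n}$. It follows that every arc has marginal mass at most $(\lambda(I)/s)^\gamma$, where
$$\gamma=\frac{\log2}{\log B},\qquad s=\frac{\varepsilon t}{4^{1/\gamma}Z}.$$

The rails of level $n$ have $\lambda$-measure at most $(1-\varepsilon)^n$. Their ladders have mass at least $tB^{-n}/Z$, so by (3.1) they are drawn in generation $O(n)$. Hence $\mu$ has property (c).

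Now apply Lemma 3.3 in $H$ around the port $\{p,q\}$. Apply it again in the resulting fragment $G$, with $\delta=\varepsilon$, and continue in this way. Let $t_j,s_j,\mu_j$ belong to the $j$th ladder. Let $\mathcal G_j$ record the first $j$ searches and the subtrees of their fragments $R',R''$. The subtree of the $j$th fragment $G$ is independent of $\mathcal G_j$, and $\varepsilon t_j\le m(G)\le(1-\varepsilon)t_j$.

Properties (a) and (c) hold, $t_{j+1}\le(1-\varepsilon)t_j$, and
$$\mathbf E[(m(H)/s_1)^a]\le C\delta^{-b},\qquad\mathbf E[(t_j/s_{j+1})^a\mid\mathcal G_j]\le C .$$
On $\{t_j>m\}$ we have
$$X_e(m)\le\sum_{i\ge j}\mathbf 1_{\{t_i>m\}}\,(m/t_i)^a\,(t_i/s_{i+1})^a .$$
The sum $\sum_i\mathbf 1_{\{t_i>m\}}(m/t_i)^a$ is bounded by a geometric series. This proves the second bound in (b). Adding the contribution of $\{t_1\le m\}$ gives the first. ∎

## 4. Convergence of the discrete trees

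In both discrete models the pattern is a chord with independent uniform endpoints; see [7, Sections 3.1 and 4]. We treat the models together, with $N_n=n$ in the homogeneous case. Let $\varphi_n(s)$ be the proportion of chord endpoints lying in $[0,s]$ at time $n$.

**Lemma 4.1.** *There is $c>0$ such that almost surely, for large $n$, every fragment of generation at most $c\log n$ has been split, and $\|\varphi_n-\Phi\|_\infty\le n^{-c}$.*

**Proof of Theorems 1.1 and 1.4.** Theorem 1.2 provides $f$. Since $\mathfrak L_\infty$ is maximal [8], a chord that crosses none of its chords belongs to it. This gives the description of the fibres in Theorem 1.1.

An accepted chord $[\![x,y]\!]$ yields a chord of the equal-arc folding within $1/N_n$ of $[\![\varphi_n(x),\varphi_n(y)]\!]$. By Lemmas 3.2(c) and 4.1, the hypothesis of Theorem 1.3(ii) holds with $\eta_n=O(n^{-c})$ and $\delta_n=1/2n$. ∎

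**Proof of Lemma 4.1.** Let $r=\lfloor c_1\log n\rfloor$, with $c_1$ small. By (3.1), we may assume that $2^r\le n^{1/20}$ and that $m_v\ge n^{-1/20}$ for $|v|\le r$. Let $N_n(v)$ be the number of chords drawn inside $F_v$ by time $n$. We claim that almost surely, uniformly in $|v|\le r$,
$$N_n(v)/N_n=m_v+O(n^{-1/10}).\tag{4.1}$$
In particular, all these fragments have been split.

Consider the homogeneous model first. By de Finetti's theorem, given the weights, each insertion descends from the root by independent choices with probabilities $W_i^{(v)}$. It stops at the first unsplit fragment. So $N_n(v)$ is within $|v|$ of a $\mathrm{Binomial}(n,m_v)$ variable, and Hoeffding's inequality gives (4.1).

In the greedy model, $N_k$ has the law of the number of maxima of $k$ uniform points in a triangle, as observed in [7]. By [3, Theorem 3],
$$\mathbf E[N_k]=\sqrt{\pi k}+O(1),\qquad\operatorname{Var}N_k=O(\sqrt k).$$
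Apply Chebyshev's inequality at $O(n^{1/10})$ values of $k$ whose square roots are about $n^{2/5}$ apart. Since $N_k$ is monotone,
$$\mathbf P\Big(\max_{k\le2n}|N_k-\sqrt{\pi k}|>Cn^{2/5}\Big)=O(n^{-1/5}).\tag{4.2}$$
The offers falling in $F_v$ after its birth drive a copy of the process $(N_k)$. Take a union bound over $|v|\le r+1$, and use Borel–Cantelli along powers of two. Eventually none of these copies has the deviation in (4.2).

The waiting time to split $F_v$ is geometric with parameter $m_v^2\ge n^{-1/10}$. So eventually all fragments of generation at most $r$ are born before time $\sqrt n$. By Hoeffding's inequality, each then receives $nm_v^2+O(n^{2/3})$ offers by time $n$. Therefore $N_n(v)=m_v\sqrt{\pi n}+O(n^{2/5})$, which proves (4.1).

Let $S_r(s)$ be the total mass of the fragments of generation $r$ that meet both $(0,s)$ and $(s,1)$. Then
$$|\varphi_n(s)-\Phi(s)|\le S_r(s)+\sum_{|v|=r}\Big|\frac{N_n(v)}{N_n}-m_v\Big|+\frac{2^r}{N_n}.\tag{4.3}$$
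The circle of such a fragment carries two marks, which separate its parts in the two intervals. Take $s$ uniform, so that the marks are initially in uniform relative position.

A child of relative length $\xi_i$ meets both parts exactly when it contains a mark. This has probability $2\xi_i-\xi_i^2$. Its own marks are then either the two old ones, or one old mark and the new port. In both cases they are again in uniform relative position, as in [7, Lemma 2.2]. Hence
$$\mathbf E\int_0^1S_r(s)\,ds=\Big(\mathbf E\sum_iW_i(2\xi_i-\xi_i^2)\Big)^r,$$
which decays geometrically in $r$. By (4.1) and (4.3), almost surely $\|\varphi_n-\Phi\|_{L^1}=O(n^{-c})$.

By Proposition 3.1, an arc shorter than $e^{-Cj}$ meets at most two fragments of generation $j$. With (3.1), this shows that $\Phi$ is Hölder continuous. Since $\varphi_n$ is monotone, a discrepancy $h$ at one point forces a discrepancy $h/2$ on an interval of length at least $ch^C$. The uniform bound follows. ∎

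## 5. Properties of the limit dendrite

We return to the map $f$ and the dendrite $K$ of Theorem 1.1.

**Proposition 5.1.** *Almost surely, $f$ induces a homeomorphism from $\mathcal T_{\mathscr M}$ onto $K$, which carries the mass measure to harmonic measure from infinity. The Hausdorff dimension of $K$ is less than $2$.*

*Proof.* The continuous height process $\mathscr M$ codes both $\mathcal T_{\mathscr M}$ and the maximal lamination $\mathfrak L_\infty$ [7, 8]. So the projection $\mathscr C\to\mathcal T_{\mathscr M}$ has the same fibres as $f$. Both measures are images of Lebesgue measure. Finally, the boundary of a simply connected domain with a Hölder continuous Riemann map has dimension less than $2$ [13]. ∎

The welding can also be recovered from the triangulation by a linear operation. For $u:\mathscr C\to\mathbb C$, put $\|u\|^2=\sum_k|k|\,|\hat u(k)|^2$. Let $\mathcal H$ be the space of continuous functions with mean zero and finite norm that agree at the two ends of each chord of $\mathfrak L_\infty$.

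**Proposition 5.2.** *Almost surely, the restriction of $f$ to $\mathscr C$ is the orthogonal projection of $z\mapsto2z$ onto $\mathcal H$.*

*Proof.* By the area theorem, $f\in\mathcal H$. Let $u\in\mathcal H$, and let $U$ be the bounded harmonic extension of $\bar u$ to $\{|z|>1\}$. Since $\hat f(1)=1$ and $\hat f(k)=0$ for $k\ge2$,
$$\langle2z-f,u\rangle=\sum_kk\,\hat f(k)\,\overline{\hat u(k)}=\lim_{r\downarrow1}\frac1{2\pi i}\oint_{|z|=r}U\,df .$$
The function $U\circ f^{-1}$ extends continuously to the plane and has finite Dirichlet integral off $K$. Jones and Smirnov [14] proved that such a function belongs to $W^{1,2}_{\mathrm{loc}}(\mathbb C)$ whenever $K$ bounds a simply connected Hölder domain. By Green's formula, the limit equals $\pi^{-1}\iint_K\bar\partial(U\circ f^{-1})$. This vanishes because $K$ has zero area. ∎

We do not know the value of the Hausdorff dimension of $K$.
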